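\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathfrak F}
\newcommand{\RR}{\mathfrak R}
\newcommand{\CC}{\mathfrak C}
\newcommand{\cA}{\mathcal A}
\newcommand{\st}[1]{\mathrm{#1}}

\begin{document}

\title{Bounded generation and the Brin--Thompson groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a functor from coloured forests to reversible machines, we prove that the Brin--Thompson group $nV$ is a product of $160$ cyclic subgroups for every $n\geq 2$. Thus an infinite simple group can be both finitely presented and boundedly generated. The same method decides bounded generation for all twisted Brin--Thompson groups, and embeds every finitely presented group in a finitely presented boundedly generated one.
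\end{abstract}

\section{Introduction}

A group is \emph{boundedly generated} if it is a product $\langle g_1\rangle\langle g_2\rangle\cdots\langle g_k\rangle$ of finitely many cyclic subgroups. The classical non-solvable examples are arithmetic. In \cite{CK} the property was established for $SL_n(\mathbb Z)$, $n\geq 3$, and in \cite{Sh} it was turned into a proof of Kazhdan's property (T). It is rare even among linear groups, see \cite{CRRZ}. Arithmetic groups are residually finite, and Bludov asked whether an infinite \emph{simple} group could be boundedly generated. Muranov \cite{Mu} showed that it can, by a small cancellation construction with infinitely many relations.

That construction does not give a finite presentation, and as far as we know it has remained open whether an infinite \emph{finitely presented} simple group can be boundedly generated. The usual candidates fail. Simple Kac--Moody lattices carry too many quasimorphisms \cite{CF}, and Thompson's groups $T$ and $V$ are excluded by a counting argument (Proposition \ref{V} below). Embedding theorems, such as the recent solution of the Boone--Higman conjecture \cite{OAI}, do not settle the matter either, since bounded generation does not pass to overgroups.

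We answer the question with a group that has been known since 2004. Brin's higher dimensional Thompson groups $nV$ are simple and finitely presented \cite{Br1,Br2,Br3,HM}, indeed of type $F_\infty$ \cite{FMWZ}, and we prove that for $n\geq 2$ they are boundedly generated. More generally we determine which of the twisted Brin--Thompson groups $SV_\Gamma$ of \cite{BZ,FWZ} are boundedly generated: apart from the case of a single coordinate, finite generation is the only obstruction. The number of cyclic factors has an absolute bound. The exact result is Theorem \ref{main}.

We borrow the language of forests and fractions from \cite{ACJ} and \cite{Jo}. There a group is realised as the group of fractions of a category of decorated forests, so that a construction need only be carried out at a single fork and then extends to the group by functoriality. In \cite{ACJ} the functor takes its values in oriented tangles, and an inconvenient arrangement of boundary points is repaired by a crossing which later cancels. Here it takes its values in reversible machines which carry a finite \emph{program} on top of one coordinate. When the program is in the way of a fork we move it to another coordinate and afterwards move it back. This lets a single element $z$ of the group execute any word in the generators. Powers of two further elements $u$ and $c$ write the word down, and every element of the group is then simulated, on a fixed part of the space, by a product
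$$u^{-L}c^{-M}z^{N}c^{M}u^{L}.$$

The observation that elements of $2V$ can behave as reversible Turing machines is due to Belk and Bleak \cite{BB}, and Callard and Salo \cite{CS} used such machines to produce distorted elements. Sauer and Schesler \cite{SS} have recently proved, by quite different means, that $nV$ has property (T) for large $n$. In general neither of the two properties implies the other.

\section{The category $\FF$ and its group of fractions.}

Let $\CC=\{0,1\}^{\mathbb N}$, let $S$ be a non-empty set and let $\Gamma$ be a group acting on $S$, not necessarily faithfully. Put $X=\CC^S\times\Gamma$. We think of the coordinates indexed by $S$ as \emph{stacks}. For a finite binary word $w$ and $s\in S$, let $[w]_s:X\to X$ be the map which prefixes $w$ to the stack $s$. A finite product of such maps is a \emph{push}. The group $\Gamma$ acts on $X$ by $\gamma(\kappa,\delta)=(\kappa\circ\gamma^{-1},\gamma\delta)$, and
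\begin{equation}\label{rel}
[v]_s[w]_s=[vw]_s,\qquad [v]_s[w]_t=[w]_t[v]_s\ \ (s\neq t),\qquad \gamma[w]_s=[w]_{\gamma s}\gamma .
\end{equation}

\begin{definition}
Let $Q$ be a finite set, whose elements we call \emph{states}. A \emph{brick} in $Q\times X$ is a set $\{q\}\times pX$ with $p$ a push, and a \emph{region} is a finite union of bricks. A \emph{piecewise map} is a bijection between two regions whose domain can be partitioned into finitely many bricks, on each of which it has the form
$$(q,px)\mapsto(q',p'\gamma x)$$
with $p,p'$ pushes and $\gamma\in\Gamma$. We call $\gamma$ the \emph{label} of the piece. The group of piecewise bijections of $X$ is denoted by $G=SV_\Gamma$.
\end{definition}

Regions form a Boolean algebra, and each is a disjoint union of bricks. Two bricks meet in a brick or not at all, so by \eqref{rel} piecewise maps are closed under composition, inversion, restriction to a region and disjoint union.

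If $\Gamma$ acts faithfully on $S$ the last coordinate of $X$ may be forgotten, and $G$ is the twisted Brin--Thompson group of \cite{BZ}. Non-faithful actions are considered in \cite{FWZ}. The elements with trivial labels form a subgroup $SV$, which is $nV$ when $|S|=n$. Each $nV$ is non-abelian and simple \cite{Br1,Br3}. For infinite $S$ the group $SV$ is a directed union of such groups, so $SV$ is always perfect.

For a region $D\subset X$ let $G_D$ be the subgroup of elements which are the identity outside $D$. If $B=pX$ is a brick and $g\in G$, write $g^B$ for the element equal to $pgp^{-1}$ on $B$ and to the identity elsewhere. Thus $g\mapsto g^B$ is an isomorphism from $G$ onto $G_B$.

\begin{lemma}\label{hom}
Any two non-empty regions are related by a piecewise map with trivial labels. A piecewise map between proper subregions of a region $D$ extends to a piecewise bijection of $D$.
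\end{lemma}
\begin{proof}
Partition both regions into bricks. Cutting a brick in half increases the number of bricks by one, so we may assume the two numbers are equal, and we then match the bricks. For the second statement, apply the first to the complements in $D$ of the domain and the range.
\end{proof}

In particular $G_D\cong G$ for every non-empty region $D$, and all the $G_D$ with $D$ proper and non-empty are conjugate in $G$.

\begin{definition}
The objects of the category $\FF$ are the non-empty finite sets. A morphism from $Q$ to $Q'$ is a bijection $Q\times X\to Q'\times X$ which is a composition of maps of the following three kinds.
\begin{enumerate}
\item A \emph{fork of colour $s\in S$}. One state $q$ is replaced by two new states $q^0,q^1$, and $(q,[i]_sx)\mapsto(q^i,x)$ for $i=0,1$. Over the other states the map is the identity.
\item A \emph{labelling} $(q,x)\mapsto(q,\gamma_qx)$, where $\gamma_q\in\Gamma$.
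\item A \emph{renaming} $(q,x)\mapsto(\sigma(q),x)$, where $\sigma$ is a bijection of finite sets.
\end{enumerate}
\end{definition}

A morphism is pictured as a binary forest with roots $Q$ and leaves $Q'$, whose vertices are coloured by $S$ and whose leaves are labelled by $\Gamma$. For example, a fork of colour $s$ followed by the inverse of a fork of colour $t$ is the baker's map $[i]_sx\mapsto[i]_tx$.

\begin{proposition}\label{frac}
Any two morphisms $f,f'$ of $\FF$ with the same source satisfy $hf=h'f'$ for some morphisms $h,h'$. Every piecewise bijection $Q\times X\to Q'\times X$ is of the form $f'^{-1}f$ with $f,f'$ morphisms of $\FF$. In particular $G$ is the group of fractions of $\FF$ at a one-point object.
\end{proposition}
\begin{proof}
For a finite set $S_0\subset S$ and $d\geq0$, fix a forest $f_{S_0,d}$ with roots $Q$ which removes exactly $d$ letters from each stack in $S_0$. Suppose the bricks $\{q_i\}\times p_iX$, $i\in I$, partition $Q\times X$, and consider a bijection $\lambda:Q\times X\to I\times X$ of the form
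$$\lambda(q_i,p_i\gamma_ix)=(i,x).$$
Every morphism of $\FF$ has this form. If $S_0$ and $d$ are large, each $p_i$ involves only stacks in $S_0$ and pushes at most $d$ letters on each. Follow $\lambda$ by the labelling $(i,x)\mapsto(i,\gamma_ix)$, by the forks which remove the remaining letters, and by a renaming. We obtain a morphism $h$ with $h\lambda=f_{S_0,d}$.

This proves the first statement. It follows that the maps $f'^{-1}f$ are closed under composition and inversion, and that they include every $\lambda$ as above. Finally, any piecewise bijection is $\lambda'^{-1}\lambda$ for two such maps, with $I$ the set of its pieces.
\end{proof}

The other two axioms of \cite{Jo} are clear: there is a morphism from a point to every object, and cancellation holds because morphisms are bijections.

\section{Reduction to commutators.}

The arguments of this section are standard for groups with small supports. In particular Lemma \ref{two} is the displacement trick of \cite{BIP}. We include the proofs in order to count factors. Our convention is $[a,b]=aba^{-1}b^{-1}$.

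\begin{lemma}\label{perfect}
The group $G$ is generated by $SV$ and the elements $\gamma^B$, where $\gamma\in\Gamma$ and $B$ is any fixed proper brick. It is perfect.
\end{lemma}
\begin{proof}
Write $g\in G$ with at least two pieces $p_ix\mapsto p_i'\gamma_ix$. Then $g=v\prod_i\gamma_i^{B_i}$, where $B_i=p_iX$ and $v\in SV$ is given by $v(p_ix)=p_i'x$. For fixed $\gamma$, the elements $\gamma^B$ with $B$ a proper brick are conjugate under $SV$ by Lemma \ref{hom}. This gives the generators.

Cutting $B$ into halves $B_0$ and $B_1$, the same formula gives $\gamma^B=v\gamma^{B_0}\gamma^{B_1}$ with $v\in SV$. Since $SV$ is perfect, the image of $\gamma^B$ in the abelianisation equals its own square, and so is trivial.
\end{proof}

\begin{lemma}\label{two}
If $A\subsetneq B$ are non-empty regions, every element of $G_A$ is a product of two commutators of elements of $G_B$.
\end{lemma}
\begin{proof}
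As $G_A\cong G$ is perfect, we may write $g\in G_A$ as $k_1\cdots k_m$ with $m\geq2$ and each $k_j$ a commutator in $G_A$. Choose disjoint non-empty regions $A_1=A,A_2,\dots,A_m$ in $B$ and piecewise maps $A\to A_j$, the first being the identity. These identify $G_{A_1}\times\cdots\times G_{A_m}$ with $(G_A)^m$, and they give an element $r\in G_B$ such that
$$r(y_1,\dots,y_m)r^{-1}=(y_m,y_1,\dots,y_{m-1}).$$
Take $y_j=k_{j+1}\cdots k_m$, so that $y_m=1$. Then $[y,r]=(k_2\cdots k_m,k_2^{-1},\dots,k_m^{-1})$. Hence $g=(k_1,\dots,k_m)\,[y,r]$, and the first factor is a commutator.
\end{proof}

\begin{lemma}\label{frag}
Partition $X$ into three non-empty regions $X_1,X_2,X_3$ and put $H_i=G_{X\setminus X_i}$. Then $G=H_1H_2H_1H_2$.
\end{lemma}
\begin{proof}
Let $g\in G$ and suppose first that $U=X\setminus(X_1\cup gX_1)$ is non-empty. Choose a non-empty region $U'\subsetneq U$. By Lemma \ref{hom} there is $a\in H_1$ with $aU'=X_2$. The set $agX_1$ misses $aU$, which strictly contains $X_2$. So $X_1$ and $agX_1$ are both proper subregions of $X\setminus X_2$, and some $b\in H_2$ agrees with $ag$ on $X_1$. Then $b^{-1}ag\in H_1$, so that $g\in H_1H_2H_1$.

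If $U$ is empty then $gX_2\subset X_1$, so $X_2\cup gX_2$ misses $X_3$. The same argument with the indices $1$ and $2$ exchanged gives $g\in H_2H_1H_2$.
\end{proof}

\begin{proposition}\label{reduce}
Let $B$ be a brick. Suppose all the commutators $[g,g']$ with $g,g'\in G_B$ lie in a fixed product of $k$ cyclic subgroups of $G$. Then $G$ is a product of $8k$ conjugates of these subgroups.
\end{proposition}
\begin{proof}
Choose a non-empty region $A\subsetneq B$. By Lemma \ref{two}, $G_A$ lies in a product of $2k$ of the cyclic subgroups. Both $H_1$ and $H_2$ are conjugate to $G_A$, and Lemma \ref{frag} applies.
\end{proof}

\section{The carrying functor.}

In this section we assume that
\begin{equation}\label{star}
|S|\geq 3,\quad\text{or}\quad |S|=2\text{ and $\Gamma$ acts trivially on $S$}.
\end{equation}
We call two of the stacks $1$ and $2$. Fix a non-empty finite alphabet $\cA$ and a further symbol $\#$. Code the elements of $\cA\cup\{\#\}$ by distinct binary words of equal length, so that $[w]_s$ makes sense for any word $w$ in these symbols.

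A point of $Q\times X$ is \emph{loaded} if it has the form $(q,[w\#]_1x)$, with $w$ a possibly empty word over $\cA$. We call $w$ its \emph{program} and $x$ its \emph{data}. Both are determined by the point. Let $L_Q$ be the set of loaded points.

\begin{definition}
A \emph{routine} from $Q$ to $Q'$ consists of a finite set $R$ of internal states and a piecewise map $\rho$ from a region of $(Q\sqcup R)\times X$ onto a region of $(R\sqcup Q')\times X$. Here $Q$, $R$ and $Q'$ are regarded as disjoint. The routine \emph{takes} $\xi\in Q\times X$ to $\xi'\in Q'\times X$ \emph{in $n$ steps} if $\rho^n(\xi)=\xi'$.
\end{definition}

Routines may be placed side by side, by taking disjoint unions, and reversed, by replacing $\rho$ with $\rho^{-1}$. A routine from $Q$ to $Q'$ may also be followed by one from $Q'$ to $Q''$. For this we take the union of the two maps and declare the states of $Q'$ internal. The union is again injective, since the two domains lie over disjoint sets of states, as do the two ranges.

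The basic example is the \emph{transfer} $\tau_{s,t}$ between distinct stacks $s$ and $t$. It has an entry state $\st{in}$, an internal state $\st{mid}$ and an exit state $\st{out}$, and is given by
\begin{align*}
(\st{in},x)&\mapsto(\st{mid},[\#]_tx),\\
(\st{mid},[a]_sx)&\mapsto(\st{mid},[a]_tx)\qquad(a\in\cA),\\
(\st{mid},[\#]_sx)&\mapsto(\st{out},x).
\end{align*}
The domains of these pieces are pairwise disjoint, and so are their ranges. Writing $\overline w$ for the word $w$ read backwards, we see from \eqref{rel} that
\begin{equation}\label{transfer}
\tau_{s,t}\text{ takes }(\st{in},[w\#]_sx)\text{ to }(\st{out},[\overline w\#]_tx)\text{ in }|w|+2\text{ steps}.
\end{equation}
To apply a transfer \emph{in each state} of $Q$ means to place $|Q|$ copies of it side by side.

\begin{definition}
The category $\RR$ has the same objects as $\FF$. A morphism from $Q$ to $Q'$ is a program-preserving bijection $\phi:L_Q\to L_{Q'}$ for which some routine takes every $\xi\in L_Q$ to $\phi(\xi)$, in a number of steps depending only on the length of the program.
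\end{definition}

Since routines can be reversed and concatenated, $\RR$ is a groupoid. The condition on the number of steps is essential: it will allow one power of an element of $G$ to treat all data at once.

For a piecewise bijection $f:Q\times X\to Q'\times X$, define $\Phi(f):L_Q\to L_{Q'}$ by letting $f$ act underneath the program:
$$\Phi(f)(q,[w\#]_1x)=(q',[w\#]_1x')\qquad\text{where }f(q,x)=(q',x').$$
Plainly $\Phi$ respects composition and inversion.

\begin{proposition}\label{functor}
$\Phi$ is a functor from $\FF$ to $\RR$. Consequently $\Phi(f)$ is a morphism of $\RR$ for every piecewise bijection $f:Q\times X\to Q'\times X$.
\end{proposition}
\begin{proof}
We must find a routine for each of the three kinds of generating morphism $f$.

A renaming, or a fork of colour $s\neq1$, commutes with $[w\#]_1$. So $f$ itself is a one-step routine for $\Phi(f)$.

A fork of colour $1$ commutes with $[\overline w\#]_2$. We apply $\tau_{1,2}$ in each state, then $f$, then $\tau_{2,1}$ in each state. By \eqref{transfer} this computes $\Phi(f)$ in $2|w|+5$ steps.

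For a labelling we first apply $f$. By \eqref{rel} it takes $(q,[w\#]_1x)$ to $(q,[w\#]_{s_q}\gamma_qx)$, where $s_q$ is the image of the stack $1$ under $\gamma_q$. By \eqref{star} there is a stack $t_q$ different from both $1$ and $s_q$. In the state $q$ we now apply $\tau_{s_q,t_q}$ followed by $\tau_{t_q,1}$. This computes $\Phi(f)$, again in $2|w|+5$ steps.

The last statement follows from Proposition \ref{frac}, because $\RR$ is a groupoid.
\end{proof}

\section{Bounded generation.}

We now let $G$ simulate itself.

\begin{proposition}\label{sim}
Suppose that \eqref{star} holds and that $G$ is finitely generated. There are a brick $B$, a region $D$ with $B\subsetneq D\subsetneq X$, and mutually conjugate elements $u,c,z\in G_D$ with the following property. For every $g\in G$, some element of
$$\Pi=\langle u\rangle\langle c\rangle\langle z\rangle\langle c\rangle\langle u\rangle$$
agrees with $g^B$ on $B$.
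\end{proposition}
\begin{proof}
We first construct $u$, $c$ and $z$ as piecewise maps, each on its own finite set of states with a distinguished state $o$.

\smallskip\noindent\emph{Making room.} Put $u(o,x)=(o,[0]_1x)$, so that
\begin{equation}\label{u}
u^L(o,x)=(o,[0^L]_1x)\qquad(L\geq0).
\end{equation}

\smallskip\noindent\emph{Writing the program.} The map $c$ has states $o$, $\st{up}$ and $\st{down}$, and is given by
\begin{align*}
(o,x)&\mapsto(\st{up},[1]_2x),\\
(\st{up},[1]_1x)&\mapsto(\st{up},[0]_2x),&(\st{up},[0]_1x)&\mapsto(\st{down},[1]_1x),\\
(\st{down},[0]_2x)&\mapsto(\st{down},[0]_1x),&(\st{down},[1]_2x)&\mapsto(o,x).
\end{align*}
The five domains are pairwise disjoint, and so are the five ranges. Following the rules we find, for all $k\geq0$ and $x\in X$,
$$c^{2k+3}(o,[1^k0]_1x)=(o,[0^k1]_1x).$$
This is the addition of one to a binary number whose least significant digit is on top of the stack. Hence for every binary word $v$ of length $L$ there is $M\geq0$ such that
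\begin{equation}\label{c}
c^M(o,[0^L]_1x)=(o,[v]_1x)\qquad\text{for all }x\in X.
\end{equation}

\smallskip\noindent\emph{Running the program.} Take for $\cA$ a finite symmetric generating set of $G$. The map $E(a,x)=(a,a(x))$ is a piecewise bijection of $\cA\times X$, so by Proposition \ref{functor} there is a routine for $\Phi(E)$. Concatenate the five routines in the left-hand column below. The right-hand column follows the point $(o,[aw\#]_1x)$, where $a\in\cA$ and $w$ is a word over $\cA$.
$$
\begin{array}{ll}
(o,[b]_1y)\mapsto(b,y)\quad(b\in\cA)\qquad&(a,[w\#]_1x)\\[2pt]
\text{the routine for }\Phi(E)&(a,[w\#]_1a(x))\\[2pt]
\tau_{1,2}\text{ in each state}&(a,[\overline w\#]_2a(x))\\[2pt]
(b,y)\mapsto(\st{in},[b]_2y)\quad(b\in\cA)&(\st{in},[a\overline w\#]_2a(x))\\[2pt]
\tau_{2,1}&(\st{out},[wa\#]_1a(x))
\end{array}
$$
Now identify the exit state of the whole routine with its entry state $o$. Before this identification no piece ended over $o$ and no piece started over the exit state, so the result is still a piecewise map. Call it $z$. It takes $(o,[aw\#]_1x)$ to $(o,[wa\#]_1a(x))$ in a number of steps depending only on $|w|$.

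Given $g\in G$, write $g=a_m\cdots a_1$ with $m\geq1$ and $a_j\in\cA$, and put $w=a_1\cdots a_m$. After $m$ rounds the program has been rotated back to $w$. So there is $N$ with
\begin{equation}\label{z}
z^N(o,[w\#]_1x)=(o,[w\#]_1g(x))\qquad\text{for all }x\in X.
\end{equation}

\smallskip\noindent\emph{Passing to $G$.} Take the disjoint union of the three maps, calling their distinguished states $o_u,o_c,o_z$. Add one new state $o$, and let $Q$ be the set of all states. By Lemma \ref{hom} the union extends to a piecewise bijection $e$ of $Q\times X$. From now on let $u$, $c$ and $z$ denote the conjugates of $e$ by the renamings which exchange $o$ with $o_u$, $o_c$ and $o_z$ respectively. Equations \eqref{u}, \eqref{c} and \eqref{z} remain true.

Finally choose pushes $p_q$, $q\in Q$, whose images are disjoint and do not cover $X$. Identify $Q\times X$ with $D=\bigcup_q p_qX$ by $(q,x)\mapsto p_qx$, and put $B=p_oX$. Extended by the identity, $u$, $c$ and $z$ are conjugate elements of $G_D$. Given $g$, take $w$ and $N$ as in \eqref{z}, let $v$ be the binary code of $w\#$, and take $L$ and $M$ as in \eqref{c}. Then
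$$u^{-L}c^{-M}z^Nc^Mu^L(o,x)=(o,g(x))\qquad\text{for all }x\in X.\qedhere$$
\end{proof}

A second stack cannot be dispensed with. The next argument is a quantitative form of the well-known fact, see \cite{Br1}, that an element of $V$ has only finitely many repelling periodic points.

\begin{proposition}\label{V}
No product of finitely many cyclic subgroups of $V$ contains Thompson's group $F$. In particular $F$, $T$ and $V$ are not boundedly generated.
\end{proposition}
\begin{proof}
Say that $g\in V$ is \emph{rigid} on a binary word $w$ if there is a word $g(w)$ with $g(wx)=g(w)x$ for all $x\in\CC$. The words on which $g$ is not rigid form a finite set $N(g)$, closed under taking prefixes. Put
$$\nu_g(d)=1+\max_w\big|\{v:\ |v|\leq d,\ wv\in N(g)\}\big| .$$

We claim that $\nu_{hg}\leq\nu_h\nu_g$. Fix $w$, and suppose $n$ words $v$ with $|v|\leq d$ have $wv\in N(g)$. These form a binary tree. Every other word of length at most $d$ is $v_0v_1$, where $v_0$ is one of at most $n+1$ words such that $g$ is rigid on $wv_0$. If $wv_0v_1\in N(hg)$ then $g(wv_0)v_1\in N(h)$. So at most $n+(n+1)(\nu_h(d)-1)$ words are counted for $hg$, which proves the claim.

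Next fix $g$. Let $N_\infty$ be the set of words $w$ for which the sequence $w,g(w),g(g(w)),\dots$ reaches $N(g)$, say after $j(w)\geq0$ steps and at the word $\epsilon(w)$. Then $N(g^n)\subset N_\infty$ for all $n\geq0$, and $w$ is determined by the pair $(j(w),\epsilon(w))$. If $i\in\{0,1\}$ and $wi\in N_\infty$, then $w\in N_\infty$ and $j(wi)=j(w)+j(\epsilon(w)i)$. As $N(g)$ is finite, there is a constant $C$ with $0\leq j(wi)-j(w)\leq C$. Therefore
$$\nu_{g^n}(d)\leq1+|N(g)|(Cd+1)\qquad\text{for all }n\geq0,$$
and a similar bound holds for $g^{-1}$.

So on any product of $k$ cyclic subgroups, $\nu_g(d)$ is bounded by a fixed polynomial in $d$. On the other hand, for each $d$ there is $g\in F$ which preserves every cylinder of depth $d$ and acts non-trivially on each. For this element $\nu_g(d)=2^{d+1}$.
\end{proof}

\begin{theorem}\label{main}
The group $G=SV_\Gamma$ is boundedly generated if and only if it is finitely generated and $|S|\geq2$. It is then a product of $160$ conjugates of a single cyclic subgroup, except possibly when $|S|=2$ and $\Gamma$ exchanges the two stacks, in which case it is a product of $322$ cyclic subgroups.
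\end{theorem}
\begin{proof}
A boundedly generated group is finitely generated. If $|S|=1$, forgetting the labels maps $G$ onto $V$, so $G$ is not boundedly generated by Proposition \ref{V}.

Suppose that $G$ is finitely generated and that \eqref{star} holds, and take $B$, $D$ and $\Pi$ from Proposition \ref{sim}. By Lemma \ref{hom} there is $r\in G$ which is the identity on $B$ and exchanges $D\setminus B$ with $X\setminus D$. Given $g_1,g_2\in G$, choose $h_i\in\Pi$ agreeing with $g_i^B$ on $B$. Then
$$h_1=g_1^Bk_1,\qquad rh_2r^{-1}=g_2^Bk_2,\qquad\text{with }k_1\in G_{D\setminus B}\text{ and }k_2\in G_{X\setminus D}.$$
We know nothing more about $k_1$ and $k_2$. However the three regions $B$, $D\setminus B$ and $X\setminus D$ are disjoint, so they disappear from the commutator, as in Galvin's argument for symmetric groups \cite{Ga}:
$$[g_1^B,g_2^B]=[h_1,rh_2r^{-1}]\in\Pi\,(r\Pi r^{-1})\,\Pi\,(r\Pi r^{-1}).$$
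Here we used $\Pi=\Pi^{-1}$. The right-hand side is a product of $20$ conjugates of $\langle u\rangle$, so by Proposition \ref{reduce} the group $G$ is a product of $160$.

There remains the case where $|S|=2$ and the kernel $K$ of the action on $S$ has index two in $\Gamma$. The labels of a finite generating set of $G$ generate $\Gamma$, so $\Gamma$ and hence $K$ are finitely generated. The elements of $G$ with all labels in $K$ form a subgroup $G'\cong SV_K$. It is finitely generated by Lemma \ref{perfect}, since $2V$ is, and so it is a product of $160$ cyclic subgroups.

Fix $\gamma\in\Gamma\setminus K$ and a proper brick $B$. For $g\in G$ let $U$ be the region on which the label of $g$ is not in $K$. If $U=\emptyset$ then $g\in G'$, and if $U=X$ then $g\in G'\gamma$. Otherwise some $v\in SV$ maps $U$ onto $B$, and $g\in G'\gamma^Bv$. Thus $G=G'\langle\gamma\rangle\langle\gamma^B\rangle G'$.
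\end{proof}

\begin{corollary}
For every $n\geq2$ the Brin--Thompson group $nV$ is a product of $160$ cyclic subgroups. In particular there are infinite simple boundedly generated groups which are finitely presented, and even of type $F_\infty$.
\end{corollary}
\begin{proof}
Take $\Gamma$ trivial. The group $nV$ is simple \cite{Br1,Br3} and of type $F_\infty$ \cite{FMWZ}.
\end{proof}

\begin{corollary}
Every finitely generated group embeds in a simple group which is a product of $160$ cyclic subgroups. Every hyperbolic group, and every $\mathrm{Aut}(F_n)$, embeds in a finitely presented simple boundedly generated group.
\end{corollary}
\begin{proof}
By \cite{BZ}, if $\Gamma$ acts faithfully on a countable set $S$ then $SV_\Gamma$ is simple, and it is finitely generated when $\Gamma$ is finitely generated and has finitely many orbits. For the first statement we may assume that $\Gamma$ is infinite, and let it act on $S=\Gamma$ by translation. The groups in the second statement embed in finitely presented twisted Brin--Thompson groups of faithful actions, by \cite{BBMZ} and \cite{BFHZ} respectively. If $|S|=1$ such a group is $V$, which we replace by $2V$.
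\end{proof}

\begin{corollary}
Every finitely presented group $\Gamma$ embeds in a finitely presented group which is a product of $160$ cyclic subgroups.
\end{corollary}
\begin{proof}
Let $\Gamma$ act trivially on $S=\{1,2\}$. Then $G=C\rtimes2V$, where $C$ is the group of locally constant maps $\CC^2\to\Gamma$. By Theorem \ref{main} it suffices to show that $G$ is finitely presented. Results of this kind are known (see \cite{FWZ} and its references), and here the proof is short.

Fix a proper brick $B$ with halves $B_0$ and $B_1$, and elements $v_i\in2V$ with $v_iB=B_i$. The stabiliser of $B$ in $2V$ is isomorphic to $2V\times2V$, so it is finitely generated. Let $P$ be the quotient of the free product $\Gamma*2V$ by the relations saying that $\Gamma$ commutes with this stabiliser, together with
$$[v_0\gamma v_0^{-1},v_1\gamma'v_1^{-1}]=1,\qquad\gamma=v_0\gamma v_0^{-1}\,v_1\gamma v_1^{-1}\qquad(\gamma,\gamma'\in\Gamma).$$
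It is enough to impose all these on generators, and $2V$ is finitely presented \cite{Br2}, so $P$ is finitely presented. Sending $\gamma$ to $\gamma^B$ defines a surjection $P\to G$, whose kernel lies in the normal closure of $\Gamma$.

For a proper non-empty region $U$, the element $\gamma_U=v\gamma v^{-1}$ of $P$ does not depend on the choice of $v\in2V$ with $vB=U$. By Lemma \ref{hom}, $2V$ is transitive on pairs $(U,U')$ of disjoint non-empty regions with proper union. For all such pairs we therefore have $[\gamma_U,\gamma'_{U'}]=1$ and $\gamma_{U\cup U'}=\gamma_U\gamma_{U'}$.

An element of the normal closure of $\Gamma$ is a product of elements $\gamma_U$. Choose a partition $U_1,\dots,U_m$ of $X$ into non-empty regions, with $m\geq3$, such that every $U$ which occurs is a union of parts. The product can then be rewritten as $(\gamma_1)_{U_1}\cdots(\gamma_m)_{U_m}$. Its image in $C$ is trivial only if every $\gamma_j$ is trivial. Hence $P\cong G$.
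\end{proof}

\begin{remark}
Apply the last corollary to Higman's universal group \cite{Hi}. We obtain one finitely presented group which is a product of $160$ cyclic subgroups and contains every finitely presented group. Its word problem is of course unsolvable.
\end{remark}

\begin{remark}
No attempt has been made to minimise the number of factors. We have also not shown that every finitely generated group with solvable word problem embeds in a finitely presented simple boundedly generated group. Theorem \ref{main} gives this for any group which embeds in a finitely presented $SV_\Gamma$ with $\Gamma$ acting faithfully.
\end{remark}

\end{document}
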